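\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\mc}{\mathcal}
\newcommand{\Ot}{\tilde O}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\aplim}{ap\,lim}

\begin{document}

\title[On the derivative of the Hausdorff dimension]{On the derivative of the Hausdorff dimension of quadratic Julia sets at typical non-hyperbolic parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37F35, Secondary 37F46, 37E05}
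\keywords{Hausdorff dimension, Julia set, quadratic family, Collet--Eckmann condition}

\begin{abstract}
Let $d(c)$ be the Hausdorff dimension of the Julia set of $z^2+c$. We find the leading term of $d(c)-d(a)$ at every slowly recurrent Collet--Eckmann parameter $a$. After a linear change of variable, it is the increment of a Riesz potential of the conformal measure of $z^2+a$ near the critical value.

This gives an asymptotic formula for the directional derivatives of $d$ along almost every external ray of the Mandelbrot set. On the real line we prove that, at almost every non-hyperbolic parameter $a$, the approximate H\"older exponent of $d$ is exactly $d(a)/2$. In particular $d$ is not monotone, and not of bounded variation, on any set of non-hyperbolic parameters of positive length.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For $c\in\C$ let $p_c(z)=z^2+c$, let $J_c$ be the Julia set of $p_c$, and let $d(c)$ be the Hausdorff dimension of $J_c$. The \emph{Mandelbrot set} $M$ consists of the parameters for which the trajectory of $0$ is bounded. For $|v|=1$ we denote by $d'_v(c)$ the derivative of $d$ at $c$ in the direction $v$.

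The function $d$ is real-analytic on the set of hyperbolic parameters \cite{Ru}. On the other hand, it equals $2$ on a residual subset of $\partial M$ \cite{Sh}. We want to know how $d$ and its derivative behave near $\partial M$.

Precise answers have been obtained at special points. For the parabolic parameter $1/4$, G. Havard and M. Zinsmeister proved in \cite{HZ}:

\medskip\noindent
\textbf{Theorem HZ.} \emph{If $c\nearrow1/4$, then $d'(c)\asymp(1/4-c)^{d(1/4)-3/2}$.}
\medskip

L. Jaksztas treated all the other directions, except for the direction of parabolic implosion, and later the tip $-2$ of $M$ (see \cite{J1}, \cite{J2}):

\medskip\noindent
\textbf{Theorem J.} \emph{For every $v\neq1$ with $|v|=1$, the expressions
$$t^{3/2-d(1/4)}\,d'_v(1/4+tv)\quad\textrm{and}\quad t^{1/2}\,d'_v(-2+tv)$$
have finite limits when $t\to0^+$.}
\medskip

Real parabolic parameters with two petals are studied in \cite{JZ}. N. Dobbs, J. Graczyk and N. Mihalache estimated $d$ for most real parameters close to $-2$, and found the lower envelope of $d$ at this point \cite{DGM1}, \cite{DGM2}.

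The parameters $1/4$ and $-2$ belong to a countable class. At a typical point of $\partial M$ the critical point is recurrent, and the results known to us concern continuity. J. Graczyk and S. Smirnov proved in \cite{GS2} (see \cite{RL1} for the non-recurrent case):

\medskip\noindent
\textbf{Theorem GS.} \emph{For almost every external ray of $M$, the dimension $d(c)$ tends to $d(a)$ when $c$ tends along the ray to its landing point $a$.}
\medskip

In this paper we find the leading term of $d$, and of its derivative, at typical parameters. We need some definitions.

We say that $a\in M$ is an \emph{SCE parameter} (slowly recurrent Collet--Eckmann) if
$$\liminf_{n\to\infty}\frac1n\log|(p_a^n)'(a)|>0\quad\textrm{and}\quad\lim_{n\to\infty}\frac1n\log|p_a^n(0)|=0.$$
Every Misiurewicz parameter is SCE. So is almost every point of $\partial M$ with respect to the harmonic measure, because there the Lyapunov exponent of the critical value exists and is positive \cite{GSw1}, \cite{Sm}, \cite{GSw2}. So is Lebesgue almost every non-hyperbolic real parameter \cite{Ly}, \cite{AM1}. The non-hyperbolic real parameters form a set of positive length \cite{Jak}.

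A probability measure $\omega$ on $J_c$ is \emph{conformal with exponent $t$} if $\omega(p_c(E))=\int_E|p_c'|^t\,d\omega$ whenever $p_c$ is injective on the Borel set $E$. For an SCE parameter $a$ we have $1\le d(a)<2$, and there is a unique conformal measure $\omega_a$ with exponent $d(a)$. Put
$$h:=d(a),\qquad U(x):=\int\frac{d\omega_a(y)}{|y-x|^{h/2}},\qquad T:=\sum_{n=0}^\infty\frac{1}{(p_a^n)'(a)}.$$
We will see that $|U(x)-U(a)|\le|x-a|^{h/2+o(1)}$ when $x\to a$. By a theorem of G. Levin \cite{Le}, $T\neq0$.

For $k\ge1$ let $\mc E_k$ be the set of SCE parameters $c$ such that
$$r^{d(c)+1/100}\le\omega_c(B(0,r))\le r^{d(c)-1/100}\quad\textrm{for all }r<1/k.$$
Every SCE parameter belongs to some $\mc E_k$ (Lemma \ref{lem:balls}).

Our main theorem is:

\begin{thm}\label{thm:main}
Let $a$ be an SCE parameter. There exist $A>0$ and $\eta>0$ such that the remainder $R(c)$ defined by
$$d(c)=d(a)+A\big(U(a+T(c-a))-U(a)\big)+R(c)$$
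has the following properties.
\begin{enumerate}
\item $R(c)\ge-|c-a|^{h/2+\eta}$ for all $c\in\C$ close enough to $a$.
\item $|R(c)|\le|c-a|^{h/2+\eta}$ for all $c$ close enough to $a$ such that $\dist(c,M)\ge|c-a|^{9/8}$.
\item For every $k$, we have $|R(c)|\le|c-a|^{h/2+\eta}$ for all $c\in\mc E_k$ close enough to $a$.
\end{enumerate}
\end{thm}

Some restriction on $c$ is necessary in the upper bound, since parameters with $d(c)=2$ accumulate at $a$. The map $c\mapsto a+T(c-a)$ is the one that appears in the similarity between $M$ and $J_a$ (see \cite{TL}, \cite{RL1}, \cite{GSw3}). The theorem says that it also carries the graph of $d$ to the graph of a potential in the dynamical plane.

For example, if $a=-2$ then $\omega_a$ is the normalized length on $[-2,2]$ and $T=2/3$. The constant is $A=2/(\pi\log2)$, as we explain after Proposition \ref{prop:I}. For $t\to0^+$ we get $1-d(-2-t)\sim\sqrt{2t/3}/(\pi\log2)$, which agrees with the asymptotics at the tip.

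Outside $M$ the expansion can be differentiated.

\begin{thm}\label{thm:der}
Let $a$ be an SCE parameter. There exists $\eta'>0$ such that if $c\to a$, $\dist(c,M)\ge|c-a|^{1+\eta'}$ and $|v|=1$, then
$$d'_v(c)=\frac{Ah}{2}\int\re\Big(\frac{Tv}{y-x}\Big)\frac{d\omega_a(y)}{|y-x|^{h/2}}+O\big(|c-a|^{h/2-1+\eta'}\big),$$
where $x=a+T(c-a)$.

For almost every external ray of $M$ this formula holds along the ray, with $a$ its landing point. Moreover, along the ray,
$$\max\big\{|\nabla d(c')|:|c'-c|\le\tfrac12\dist(c,M)\big\}=|c-a|^{d(a)/2-1+o(1)}\longrightarrow\infty.$$
\end{thm}

We do not claim that the integral is large at each individual point of the ray.

Let us now restrict $d$ to the real line. This function is discontinuous at every SCE parameter $a$ near which the dimension takes values bounded away from $d(a)$, so the natural notion of limit here is the approximate one. We write $\aplim_{c\to a}F(c)=0$ if for every $\delta>0$ the set $\{c\in\R:|F(c)|>\delta\}$ has Lebesgue density $0$ at $a$.

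\begin{thm}\label{thm:real}
For Lebesgue almost every non-hyperbolic $a\in\R$,
$$\aplim_{c\to a}\frac{d(c)-d(a)}{|c-a|^\beta}=0\quad\textrm{if and only if}\quad\beta<\frac{d(a)}2.$$
\end{thm}

Since $d(a)<2$, the alternative between regular and stochastic dynamics can be read off from the dimension.

\begin{cor}\label{cor:real}
For almost every $a\in\R$, the function $d|_\R$ is approximately differentiable at $a$ if and only if $p_a$ is hyperbolic. If $E\subset\R$ is a set of non-hyperbolic parameters of positive length, then $d|_E$ is not of bounded variation. In particular it is not monotone.
\end{cor}

The second statement follows from the first, because a function of bounded variation on $E$ is approximately differentiable almost everywhere on $E$.

We prove Theorem \ref{thm:main} by inducing on a disc $B(0,\rho)$, where $\rho^2$ is only slightly larger than $|c-a|$. The first return map to this disc is nearly affine on most of its branches, so Bowen's equation becomes a scalar equation. The main effect of the perturbation is to move the critical value by $T(c-a)$ relative to the Julia set. The use of a small hole is in the spirit of \cite{KL}, and we rely on the binding argument of \cite{BC} and the inducing scheme of \cite{PR}. An analogous loss of regularity is known for absolutely continuous invariant measures of unimodal maps \cite{BBS}.

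Theorem \ref{thm:real} needs one more ingredient. The potential $U$ is strictly subharmonic off $J_a$, but its restriction to a line could in principle be smooth. In Section \ref{sec:real} we show that this would make a blow-up of $\omega_a$ invariant under translations.

Notation. We fix an SCE parameter $a$ and write $f=p_a$, $J=J_a$, $\omega=\omega_a$, $a_n=f^n(0)$, $Df^n=(f^n)'$ and $\Gamma_n=|Df^n(a)|$. Unless stated otherwise, $z_j=f^j(z)$. The constants $C$ depend only on $a$, and $X\asymp Y$ means $C^{-1}\le X/Y\le C$. All terms $o(1)$ are uniform in the remaining variables. Once a small radius $\rho$ is chosen, $\Ot(Y)$ denotes a quantity whose modulus is at most $\rho^{-o(1)}Y$ as $\rho\to0$.

\section{Collet--Eckmann polynomials}\label{sec:CE}

\subsection{}
We will use the following known facts.

(F1) The filled-in Julia set of $f$ equals $J$. There exist $\la>1$ and $r_0>0$ such that for $y\in J$ the components of $f^{-n}(B(y,r_0))$ have diameters at most $C\la^{-n}$. Moreover $\Gamma_n\ge C^{-1}\la^n$, and $|Df^n(\zeta)|\ge C^{-1}\la^n$ whenever $f^n(\zeta)=0$ (see \cite{GS1}, \cite{PRS}).

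(F2) If $r$ is small and $n\ge1$, then a component of $f^{-n}(B(0,r))$ that contains $0$ is contained in $B(0,r/2)$. This is a special case of backward contraction \cite{RL2}.

(F3) We have $1\le h<2$, and the conformal measure $\omega$ with exponent $h$ exists, is unique, and has no atoms (see \cite{P2}, \cite{GS1}, \cite{PR}).

(F4) There are small topological discs $0\in V\Subset\hat V$, disjoint discs $W\subset V$ which cover $\omega$-almost all of $V$, and integers $m=m(W)\ge1$, with the following properties \cite{PR}. The map $G$, equal to $f^{m(W)}$ on $W$, sends each $W$ conformally onto $V$. All inverse branches of all iterates $G^k$ extend univalently to $\hat V$. Finally, $\omega(m>n)$ decays exponentially in $n$.

(F5) For every $c\in\C$ there is a conformal measure of $p_c$ whose exponent is the hyperbolic dimension, and hence at most $d(c)$ (see \cite{DU}, \cite{P1}). If $c\notin M$, the exponent is $d(c)$ and almost every trajectory is dense in $J_c$. Every conformal measure has support $J_c$.

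\subsection{}
We begin with the binding period.

\begin{lem}\label{lem:bind}
For every small $r$ there is $p=p(r)\le C\log(1/r)$ such that $\Gamma_p=r^{-1+o(1)}$, and for $|y-a|\le r$ and $j\le p$ we have $|y_j|\ge r^{o(1)}$ and
$$\Big|\frac{Df^j(y)}{Df^j(a)}-1\Big|\le\min\Big(\frac12,\ r^{1-o(1)}\max_{i\le j}\Gamma_i\Big).$$
\end{lem}

\begin{proof}
Let $P$ be the largest integer with $r\sum_{i<P}\Gamma_i/|a_{i+1}|\le1/10$. By (F1), $P\le C\log(1/r)$. So slow recurrence gives $|a_{i+1}|\ge r^{o(1)}$ for $i\le P$. By induction, $|y_i-a_{i+1}|\le2r\Gamma_i\le|a_{i+1}|/5$ for $i<P$, and the chain rule gives the distortion estimate for $j\le P$.

By the maximality of $P$, some $i\le P$ satisfies $\Gamma_i\ge r^{-1+o(1)}$. We take $p=i-1$. Then $\Gamma_i/4\le\Gamma_p\le1/r$.
\end{proof}

The next lemma provides a large Koebe space for first entries.

\begin{lem}\label{lem:room}
Let $r$ be small. If $|z_n|\le r\le\min_{j<n}|z_j|$, then the branch of $f^{-n}$ that sends $z_n$ to $z$ is univalent on $B(0,r^{3/4})$, and $|Df^n(z)|\ge C^{-1}\la^n$.
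\end{lem}

\begin{proof}
\emph{Step 1.} We show by induction on $n$ that for small $R$ every component $W$ of $f^{-n}(B(0,R))$ has diameter at most $CR$. Consider the corresponding chain of pullbacks of $B(0,2R)$. If none of the pullbacks contains $0$, we use Koebe's theorem and (F1). Otherwise one of them lies in $B(0,R)$ by (F2). Then $W$ lies in a component of $f^{-j}(B(0,R))$ with $j<n$.

\emph{Step 2.} Let $R=r^{3/4}$, and let $W_j\ni z_j$ be the pullbacks of $B(0,R)$. Suppose that $0\in W_j$ for some $j<n$. By (F2), $a\in W_{j+1}\subset B(a,R^2)$. If $p=p(R^2)$, then Lemma \ref{lem:bind} gives $j+1+p<n$. Together with Step 1 it gives
$$|z_j|^2\le\diam W_{j+1}\le CR/\Gamma_p=R^{3-o(1)}<r^2,$$
a contradiction. So the branch is univalent. The last statement follows from Koebe's theorem and (F1).
\end{proof}

\begin{lem}\label{lem:exp}
After decreasing $\la>1$, for all $z\in J$ and $n\ge1$ we have
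$$|Df^n(z)|\ge C^{-1}\la^n\min_{j<n}|z_j|.$$
\end{lem}

\begin{proof}
Let $r=|z_j|$ be the minimum. If $r\ge r_1$, where $r_1$ is fixed, then by (F1) a disc of definite size around $z_n$ pulls back univalently. The Schwarz lemma gives the estimate, with a constant that depends on $r_1$.

For $r<r_1$ we use induction on $n$. By Lemma \ref{lem:room}, $|Df^{j+1}(z)|\ge C^{-1}\la^jr$. Let $p=p(r^2)$. If $n\le j+1+p$, we conclude by Lemma \ref{lem:bind} and (F1). Otherwise, the next $p$ steps contribute a factor $r^{-2+o(1)}$, and the inductive hypothesis applies to the remaining steps. Since $p\le C\log(1/r)$, we can choose the new $\la$ close to $1$, and then $r_1$ small, so that $r^{-1+o(1)}\ge C\la^{p+1}$. This closes the induction.
\end{proof}

Let us apply Lemma \ref{lem:exp} to the critical trajectory and use slow recurrence. For $p=p(r)$ we get
\begin{equation}\label{eq:Gamma}
\max_{i\le j}\Gamma_i\le r^{-o(1)}\Gamma_j\quad(j\le p),\qquad\sum_{k>p}\Gamma_k^{-1}\le r^{1-o(1)}.
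\end{equation}

\section{The conformal measure}\label{sec:conf}

\subsection{}
By conformality, for $\vp\ge0$ we have
\begin{equation}\label{eq:fold}
\int_{B(0,r)}\vp\circ f\,d\omega=2^{1-h}\int_{B(a,r^2)}\frac{\vp(y)}{|y-a|^{h/2}}\,d\omega(y).
\end{equation}

\begin{lem}\label{lem:balls}
When $r\to0$, we have $\omega(B(a,r))=r^{h+o(1)}$ and $\omega(B(0,r))=r^{h+o(1)}$. Moreover $\omega(B(y,r))\le r^{h+o(1)}$, uniformly in $y\in\C$.
\end{lem}

\begin{proof}
\emph{Step 1.} By (F1), a disc of radius $s$ centered in $J$ covers a disc of radius $r_0$ centered in $J$ after $C\log(1/s)$ steps. So its measure is at least $s^C$. The map $f^{p(r)}$ is univalent on $B(a,r)$ with bounded distortion, and its image contains a disc of radius $r^{o(1)}$ centered in $J$. Hence $\omega(B(a,r))=\Gamma_p^{-h}r^{o(1)}=r^{h+o(1)}$. The second estimate follows from (\ref{eq:fold}).

\emph{Step 2.} We may assume that $y\in J$. Let $L=\log^2(1/r)$, and let $n$ be the first time at which $Lr|Df^n(y)|\ge|y_n|$. Let $k\le n$. Apply Lemma \ref{lem:room} at the time $j<k$ of closest approach to $0$. We get $\min_{j<k}|y_j|\ge C^{-1}r$. So $|Df^k(y)|\ge C^{-1}r\la^k$ by Lemma \ref{lem:exp}, and therefore $n\le C\log(1/r)$.

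It follows that $\sum_{j<n}r|Df^j(y)|/|y_j|\le n/L$ is small. Thus $f^n$ is univalent on $B(y,r)$, with bounded distortion. The image lies in $B(0,CLs)$, where $s=r|Df^n(y)|\ge C^{-1}r^2$. Hence $\omega(B(y,r))\le C(r/s)^h\omega(B(0,CLs))\le r^{h+o(1)}$.
\end{proof}

Summing over dyadic annuli, we obtain
\begin{equation}\label{eq:dyadic}
\begin{split}
\int_{B(x,r)}|y-x|^{-s}d\omega(y)&\le r^{h-s+o(1)}\quad\textrm{if }0<s<h,\\
\int_{\C\setminus B(x,r)}|y-x|^{-s}d\omega(y)&\le r^{h-s+o(1)}\quad\textrm{if }s>h.
\end{split}
\end{equation}
Since $h/2<h<h/2+1$, this implies
\begin{equation}\label{eq:holder}
\int\big||y-x|^{-h/2}-|y-a|^{-h/2}\big|\,d\omega(y)\le|x-a|^{h/2+o(1)}.
\end{equation}

\subsection{}
From now on $\rho$ is small. Let $\tau_r(y):=\min\{j\ge0:|y_j|<r\}$, and define
$$X(y):=\rho^h\tau_{\rho/4}(y)+\rho^2\sum_{j<\tau_{\rho/4}(y)}|y_j|^{-2}.$$
This function will control all the errors. We show that typically it is of size $\rho^{o(1)}$.

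\begin{lem}\label{lem:entry}
\begin{enumerate}
\item For $n\ge1$ we have $\omega(\tau_\rho\le n)=\Ot(n\rho^h)$.
\item For every $\delta\in(0,1)$ and all small $\rho$ we have $\int e^{\rho^\delta X}d\omega\le\rho^{-3}$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1.} Let $q=\lceil C_1\log(1/\rho)\rceil$, where $C_1$ is so large that $\int_{m>q}e^{\gamma m}d\omega\le\rho^3$ for some fixed $\gamma>0$. We also require that the domains of the branches of $G^q$ have diameters less than $\rho/8$.

For $j\le q$, all branches of $f^{-j}$ are univalent on a disc $B(0,2s)$ with $s=\rho^{o(1)}$, by slow recurrence. Koebe's theorem gives $\omega(f^{-j}(B(0,r)))\le C\omega(B(0,r))/\omega(B(0,s))$ for $r<s$. Consequently, for $\rho\le r\le2$,
\begin{equation}\label{eq:Er}
\omega(E_r)=\Ot(r^h),\quad\textrm{where }E_r:=\{z\in V:\min_{j<m}|z_j|<r\}.
\end{equation}

Fix $k$ such that $f^k(V)\supset J$. Then $\omega(S)\le C\omega(V\cap f^{-k}(S))$ for every Borel set $S$. If $z\in V$ and $\tau_\rho(z_k)\le n$, then $G^i(z)\in E_\rho$ for some $i\le n+k$. By bounded distortion, $\omega(G^{-i}(E_\rho))\le C\omega(E_\rho)$. This proves the first statement.

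\emph{Step 2.} On each $W$ define the constant
$$Y:=\rho^hm+\sup_{z\in W}\sum_{j<m}\min(1,\rho^2|z_j|^{-2})\le2m.$$
For $j<m$ the inverse branch from $\hat V$ onto a neighborhood of $f^j(W)$ omits $0$. So the values of $|z_j|$ on $W$ are comparable. Summing (\ref{eq:Er}) over dyadic $r\ge\rho$ and using $h<2$, we get $\int_VY\,d\omega=\Ot(\rho^h)$.

Let $s=32\rho^\delta$. On $\{m\le q\}$ we have $sY\le1$. Therefore $\int_V(e^{sY}-1)\,d\omega\le\rho^{h+3\delta/4}$. Write $S_nY=\sum_{i<n}Y\circ G^i$. Conditioning successively on the branches and using bounded distortion, we obtain
\begin{equation}\label{eq:SY}
\int_Ve^{sS_nY}d\omega\le\exp(Cn\rho^{h+3\delta/4}).
\end{equation}

\emph{Step 3.} Let $\theta(z)$ be the first $i\ge k$ with $G^i(z)\in B(0,\rho/4)$. The domains of the branches of $G^q$ that meet $B(0,\rho/8)$ lie in $B(0,\rho/4)$, and their total measure is $\rho^{h+o(1)}$. Conditioning on blocks of $q$ steps, we get
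$$\omega(\theta\ge n)\le C\exp(-n\rho^{h+\delta/2}).$$
We have $X(z_k)\le16S_{\theta}Y(z)$. The Cauchy--Schwarz inequality and (\ref{eq:SY}) give
$$\int e^{\rho^\delta X}d\omega\le C\sum_n\omega(\theta\ge n)^{1/2}\Big(\int_Ve^{sS_nY}d\omega\Big)^{1/2}\le C\rho^{-h-\delta/2}.\qedhere$$
\end{proof}

\begin{cor}\label{cor:moment}
For every $\delta>0$, $x\in\C$ and $\rho^3\le r\le\rho$ we have
$$\int_{B(x,r)}|y-x|^{-h/2}e^{\rho^\delta X(y)}d\omega(y)=\Ot(r^{h/2}).$$
\end{cor}

\begin{proof}
We may assume that $\delta<1$. H\"older's inequality and Lemma \ref{lem:entry}, applied with $\delta/2$, give
$$\int_{B(x,r)}e^{3\rho^\delta X}d\omega\le\omega(B(x,r))^{1-3\rho^{\delta/2}}\rho^{-9\rho^{\delta/2}}=\Ot(r^h).$$
Now apply H\"older's inequality with exponents $3/2$ and $3$, and use (\ref{eq:dyadic}) with $s=3h/4$.
\end{proof}

\section{Perturbation of backward trajectories}\label{sec:shadow}

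Put $\kappa:=\rho^{1/10}$, $\ve:=c-a$ and $x:=a+T\ve$. In this section and the next one we assume that
\begin{equation}\label{eq:range}
|\ve|\le\frac{\kappa\rho^2}{\log(1/\rho)},\qquad|w|<\rho^{19/20}.
\end{equation}
Let $\mc P(r)$ be the set of points $\zeta$ such that $\zeta_n=0$ for some $n=n(\zeta)\ge1$, and $|\zeta_j|\ge r$ for $j<n$. In the following lemma $z_j$ denotes a trajectory of $p_c$.

\begin{lem}\label{lem:shadow}
For every $\zeta\in\mc P(\rho/2)$ there is a trajectory $z=z_0,\dots,z_n=w$ of $p_c$, where $n=n(\zeta)$, which depends holomorphically on $(c,w)$ and has the following properties.
\begin{enumerate}
\item We have $|z_j/\zeta_j-1|\le\kappa/2$ for $j<n$, and
$$\sum_{j<n}|z_j/\zeta_j-1|\le C\kappa(1+X(\zeta)).$$
\item If $|z-c|\le\rho^2$, then $|\zeta-a|\le2\rho^2$. If $|\zeta-a|\le2\rho^2$, then
$$|(z-c)-(\zeta-x)|\le\rho^{14/5},\qquad\log|Dp_c^n(z)|\ge\tfrac32\log(1/\rho)+n/C.$$
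\item Different points $\zeta$ give different trajectories. Every trajectory of $p_c$ with $z_n=w$, $n\ge1$ and $|z_j|\ge\rho$ for $j<n$ is obtained in this way.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1.} We construct $z_j$ by descending induction. At each step we choose the preimage for which $|z_j-\zeta_j|\le|z_j+\zeta_j|$. Write $e_j=z_j-\zeta_j$ and $\Pi_{j,k}=\prod_{j\le i<k}(z_i+\zeta_i)$. Since $e_{j+1}=e_j(z_j+\zeta_j)+\ve$, for $j<l\le n$ we have
\begin{equation}\label{eq:e}
e_j=\frac{e_l}{\Pi_{j,l}}-\ve\sum_{k=j+1}^l\frac1{\Pi_{j,k}}.
\end{equation}
By the choice of $z_j$ and the inductive hypothesis,
$$|\Pi_{j,k}|\ge\tfrac12(1-\kappa)^{k-j}|Df^{k-j}(\zeta_j)|.$$

The branch of $f^{-(n-j)}$ that sends $0$ to $\zeta_j$ is univalent on $B(0,(\rho/2)^{3/4})$ by Lemma \ref{lem:room}, and it omits $0$. So $|Df^{n-j}(\zeta_j)|^{-1}\le C|\zeta_j|\rho^{-3/4}$. We use this for $n-j\le C\log(1/\rho)$, and (F1) for larger $n-j$. We get
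$$|\Pi_{j,n}|^{-1}\le C\min\big(|\zeta_j|\rho^{-3/4},\la^{-(n-j)/2}\big).$$
Now (\ref{eq:e}) with $l=n$ and Lemma \ref{lem:exp} give
\begin{equation}\label{eq:ej}
|e_j|\le C|w|\min\big(|\zeta_j|\rho^{-3/4},\la^{-(n-j)/2}\big)+C|\ve|\sum_{i=j}^{n-1}\frac{\la^{-(i-j)/2}}{|\zeta_i|}.
\end{equation}
Hence $|e_j|\le\kappa|\zeta_j|/2$, and the induction continues. We also see that $|e_j|\le C\rho^{19/20}$.

Divide (\ref{eq:ej}) by $|\zeta_j|$ and sum over $j$. The first terms add up to at most $C\rho^{1/5}\log(1/\rho)$. The second ones add up to at most $C|\ve|\sum|\zeta_j|^{-2}\le C\kappa X(\zeta)$. This proves (1).

\emph{Step 2.} Suppose that $|\zeta-a|\le\rho^{9/10}$. Let $r=\max(|\zeta-a|,\rho^2)$ and $p=p(r)$. By Lemma \ref{lem:bind} we have $p<n$, and $|\zeta_j|\ge\rho^{o(1)}$ for $j\le p$. The same lemma and (\ref{eq:Gamma}) give, for $k\le p$,
$$\frac1{\Pi_{0,k}}=\frac1{Df^k(a)}+\Ot(r+\rho^{19/20}).$$
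We also have $e_p/\Pi_{0,p}=\Ot(\rho^{19/20}r)$. So (\ref{eq:e}) with $j=0$, $l=p$, together with (\ref{eq:Gamma}) and $|\ve|\le\rho^2\le r$, yields
$$|(z-c)-(\zeta-x)|=|e_0+(T-1)\ve|\le\rho^{9/10}r.$$

If $|z-c|\le\rho^2$, then $|\zeta-a|\le C\rho^{19/20}$ by Step 1, and the last inequality improves this to $|\zeta-a|\le2\rho^2$. If $|\zeta-a|\le2\rho^2$, it gives the first estimate in (2). The second estimate follows from (1), because $|Df^n(\zeta)|\ge C^{-1}\Gamma_p\la^{n-p}$, $\Gamma_p=\rho^{-2+o(1)}$ and $p\le C\log(1/\rho)$.

\emph{Step 3.} Consider two different backward trajectories of $0$ of the same length. At the last place where they differ they are opposite. So, by (1), the corresponding trajectories of $p_c$ differ.

Conversely, given $z_0,\dots,z_n$, choose $\zeta_j$ backwards from $\zeta_n=0$ by the rule of Step 1. Suppose that $j<n$ is the last index with $|\zeta_j|<\rho/2$. Then $\zeta_{j+1}\in\mc P(\rho/2)$ and $|\zeta_{j+1}-a|<\rho^2/4$. By (2), $|z_j|^2=|z_{j+1}-c|<\rho^2$, a contradiction. Thus $\zeta\in\mc P(\rho/2)$.
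\end{proof}

\section{The sum over first returns}\label{sec:return}

\subsection{}
Let $B:=B(0,\rho)$ and $\sigma:=\rho^{5/2}$. We call $\rho$ \emph{good} if
$$\omega\big(\{y:||y|-\rho|\le3\kappa\rho\}\big)\le30\kappa\,\omega(B(0,2\rho)).$$
Averaging over $\rho$, we see that for small $r$ the interval $[r,3r/2]$ contains a good radius. We assume from now on that $\rho$ is good.

Define
$$\Lambda(c,w,t):=\sum2^{1-t}|z-c|^{-t/2}|Dp_c^n(z)|^{-t}.$$
The sum is taken over all trajectories $z=z_0,\dots,z_n=w$ of $p_c$ such that $\sigma\le|z-c|<\rho^2$ and $|z_j|\ge\rho$ for $j<n$. Each term is the sum of $|Dp_c^{n+1}(y)|^{-t}$ over the two preimages $y$ of $z$. By Lemma \ref{lem:shadow} (2) these derivatives have modulus greater than $1$. So $\Lambda$ is decreasing in $t$.

If $\omega'$ is a conformal measure of $p_c$ with exponent $t$, then
\begin{equation}\label{eq:bowen}
\int_B\Lambda(c,w,t)\,d\omega'(w)=\omega'\big(\{y:\rho^{5/4}\le|y|<\rho,\ y\textrm{ returns to }B\}\big).
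\end{equation}

For $\zeta\in\mc P(\rho/2)$, let $z$ be given by Lemma \ref{lem:shadow}. We put
$$\pi_{c,w}(\zeta):=2^{1-h}|z-c|^{-h/2}|Df^{n(\zeta)}(\zeta)|^{-h}$$
if the trajectory of $z$ occurs in $\Lambda(c,w,t)$, and $\pi_{c,w}(\zeta):=0$ otherwise.

\begin{lem}\label{lem:weights}
Under the assumption (\ref{eq:range}), we have
\begin{enumerate}
\item $\sum_\zeta\pi_{c,w}(\zeta)=1+2^{1-h}(U(x)-U(a))/\omega(B)+\Ot(\kappa)$,
\item $\sum_\zeta|\pi_{c,w}(\zeta)-\pi_{a,0}(\zeta)|=\Ot(\kappa^{1/2})$,
\item $\sum_\zeta\pi_{c,w}(\zeta)e^{\rho^\delta X(\zeta)}=\Ot(1)$ for every $\delta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1.} Let $D_\zeta(r)$ be the image of $B(0,r)$ under the branch of $f^{-n(\zeta)}$ that sends $0$ to $\zeta$. Let $r_\pm=(1\pm2\kappa)\rho$. Since $\rho$ is good, Lemma \ref{lem:room} and Koebe's theorem give
$$\omega(D_\zeta(r_\pm))=(1+\Ot(\kappa))\,\omega(B)\,|Df^{n(\zeta)}(\zeta)|^{-h}.$$
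Lemma \ref{lem:shadow} with $c=a$ has three consequences. First, the sets $D_\zeta(r_-)$ with $\zeta\in\mc P((1-\kappa)\rho)$ are disjoint, because $n(\zeta)$ is the time of first entry of their points into $B(0,r_-)$. Second, the sets $D_\zeta(r_+)$ with $\zeta\in\mc P((1+\kappa)\rho)$ cover $\omega$-almost all of $B(a,\rho^2)$. Third, if one of these sets meets $B(a,\rho^2)$, or if $|\zeta-a|\le2\rho^2$, then its diameter is at most $2\rho^{14/5}$.

\emph{Step 2.} If $\pi_{c,w}(\zeta)\neq0$, then $\zeta\in\mc P((1-\kappa)\rho)$ and $D_\zeta(r_-)\subset B(a,(1+2\kappa)\rho^2)$. For $y\in D_\zeta(r_\pm)$ we then have $|y-x|=(1+O(\rho^{3/10}))|z-c|$.

In the other direction, let
$$Q:=B(a,(1-2\kappa)\rho^2)\setminus B(x,2\sigma).$$
If $\zeta\in\mc P((1+\kappa)\rho)$ and $D_\zeta(r_+)$ meets $Q$, then $\pi_{c,w}(\zeta)\neq0$.

Therefore $2^{h-1}\omega(B)\sum\pi_{c,w}$ lies, up to factors $1+\Ot(\kappa)$, between the integrals of $|y-x|^{-h/2}d\omega(y)$ over $Q$ and over $B(a,(1+2\kappa)\rho^2)$. These two integrals differ by $\Ot(\kappa\rho^h)$. Indeed, $B(x,2\sigma)$ contributes $\Ot(\rho^{5h/4})$ by (\ref{eq:dyadic}), and the thin annulus is estimated by (\ref{eq:fold}), since $\rho$ is good.

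Finally, (\ref{eq:fold}) and (\ref{eq:dyadic}) give
$$\int_{B(a,\rho^2)}\frac{d\omega(y)}{|y-x|^{h/2}}=2^{h-1}\omega(B)+U(x)-U(a)+\Ot(|\ve|\rho^{h-2}).$$
This proves (1).

\emph{Step 3.} Apply the upper estimate of Step 2 to $\max(\pi_{c,w},\pi_{a,0})$, and the lower one to $\min(\pi_{c,w},\pi_{a,0})$. The kernel is then replaced by the maximum, respectively the minimum, of $|y-x|^{-h/2}$ and $|y-a|^{-h/2}$. By (\ref{eq:holder}) the two sums differ by $\Ot(\kappa+|\ve|^{h/2}\rho^{-h})=\Ot(\kappa^{1/2})$. This is (2).

The sets $D_\zeta(\rho/4)$ are disjoint, their measures are $\rho^{h+o(1)}|Df^{n(\zeta)}(\zeta)|^{-h}$, and $X\ge X(\zeta)/2$ on them. So (3) follows from Corollary \ref{cor:moment} with $r=4\rho^2$.
\end{proof}

\subsection{}
For $y\in B$, let $\ell_\rho(y)$ be the logarithm of the modulus of the derivative of the first return map of $f$ to $B$. Put
$$I(\rho):=\int_B\ell_\rho\,d\omega.$$
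By Lemma \ref{lem:exp}, $|\ell_\rho(y)|\le C\rho^{-h}X(f(y))+|\log|y||+C\log(1/\rho)$. So (\ref{eq:fold}) and Corollary \ref{cor:moment} give
\begin{equation}\label{eq:ell}
\int_{B(0,r)}|\ell_\rho|\,d\omega=\Ot\big((r/\rho)^h\big)\quad\textrm{for }\rho^{3/2}\le r\le\rho.
\end{equation}

The next proposition is the main step in the proof of Theorem \ref{thm:main}.

\begin{prop}\label{prop:Lambda}
Assume (\ref{eq:range}), and let $|t-h|=u\rho^h$ with $u\le\kappa^{1/3}$. Then
$$\Lambda(c,w,t)=1+\frac{2^{1-h}(U(x)-U(a))-(t-h)I(\rho)}{\omega(B)}+\Ot(\kappa+u\kappa^{1/4}).$$
\end{prop}

\begin{proof}
Let $L(\zeta)=\log|Df^{n(\zeta)}(\zeta)|$. Then $|L|\le C\rho^{-h}X$. By Lemma \ref{lem:shadow},
$$\Lambda(c,w,t)=\sum_\zeta\pi_{c,w}(\zeta)\exp\big(-(t-h)L(\zeta)+O(\kappa(1+X(\zeta)))\big).$$
The exponent is $O((u+\kappa)(1+X))$. We expand the exponential to first order and use Lemma \ref{lem:weights} (3). We get
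$$\Lambda(c,w,t)=\sum\pi_{c,w}-(t-h)\sum\pi_{c,w}L+\Ot(\kappa+u^2).$$
Let $E=\sum\pi_{a,0}L$. The Cauchy--Schwarz inequality and Lemma \ref{lem:weights} (2), (3) give
$$\sum\pi_{c,w}L=E+\Ot(\rho^{-h}\kappa^{1/4}).$$

It remains to compare $E$ with $I(\rho)$. We change variables as in (\ref{eq:bowen}), with $c=a$ and $t=h$. On the branch given by $\zeta$ we have $\ell_\rho=L(\zeta)+O(\log(1/\rho)+\kappa X(\zeta))$. So the same estimates give
$$\int_{B\setminus B(0,\rho^{5/4})}\ell_\rho\,d\omega=\omega(B)\big(E+\Ot(\rho^{-h}\kappa^{1/4})\big).$$
By (\ref{eq:ell}), the disc $B(0,\rho^{5/4})$ contributes only $\Ot(\rho^{1/4})$ to $I(\rho)$. The statement now follows from Lemma \ref{lem:weights} (1).
\end{proof}

\begin{prop}\label{prop:I}
There exists $I>0$ such that $I(\rho)=I+O(\rho^{1/200})$ for good radii $\rho$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\rho'$ be good, $\rho^{1.05}\le\rho'\le\rho^{1.01}$, and let $B'=B(0,\rho')$. Let $\Lambda'$ be the sum defined with $\rho'$ in place of $\rho$, and let $B''=B'\setminus B(0,\rho'^{5/4})$.

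A return to $B'$ splits into consecutive returns to $B$. The first one starts in $B'$ and the others start in $B\setminus B'$. By conformality,
$$\int_{B''}\ell_{\rho'}\,d\omega=\int_{B''}\ell_\rho\,d\omega+\int_{B\setminus B'}\ell_\rho(w)\,\Lambda'(a,w,h)\,d\omega(w).$$
Since $\rho\le\rho'^{19/20}$, Proposition \ref{prop:Lambda} gives $\Lambda'(a,w,h)=1+\Ot(\kappa)$ on $B$. Using (\ref{eq:ell}) for both radii, we get $I(\rho')=I(\rho)+\Ot(\rho^{1/100})$.

Two good radii can be joined by a chain of such steps. (If they are too close, we compare both with a third, smaller one.) So $I(\rho)=I+O(\rho^{1/200})$ for some $I\in\R$.

\emph{Step 2.} We prove that $I>0$. Let $\delta=1/1000$, $n=\rho^{\delta-h}$ and
$$S=\{y\in B(a,\rho^2):\tau_\rho(y)\le n\}.$$
Lemma \ref{lem:bind} with $r=\rho^2$ and Lemma \ref{lem:entry} (1) give $\omega(S)=\Ot(\rho^{2h+\delta})$. By (\ref{eq:fold}), H\"older's inequality and (\ref{eq:dyadic}), we have $\omega(f^{-1}(S))=\Ot(\rho^{h+\delta/3})$. So the return time exceeds $n$ on most of $B$.

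By Lemma \ref{lem:shadow} (2), outside $B(0,\rho^{5/4})$ the function $\ell_\rho$ is at least $C^{-1}$ times the return time. Hence $I(\rho)\ge\rho^{\delta+o(1)}$. Together with Step 1, this excludes $I\le0$.
\end{proof}

The constant in Theorem \ref{thm:main} will be $A:=2^{1-h}/I$. For $a=-2$, the invariant probability measure equivalent to $\omega$ has density $2/\pi$ at $0$ and Lyapunov exponent $\log2$. So Kac's formula gives $I=(\pi/2)\log2$.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:der}}\label{sec:proofs}

Given $c\neq a$ close to $a$, we choose a good radius $\rho$ such that
$$2|\ve|\le\frac{\kappa\rho^2}{\log(1/\rho)}\le C|\ve|.$$
Thus $|\ve|=\rho^{21/10+o(1)}$. First we relate the distance from $M$ to distances in the dynamical planes.

\begin{lem}\label{lem:dist}
If $r:=\dist(c,M)\ge|\ve|^{9/8}$, then $\dist(x,J)\ge|T|r/4$ and $\omega_c(B(0,\rho^{5/4}))=0$, where $\omega_c$ is the measure from (F5).
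\end{lem}

\begin{proof}
Note that $\sigma=o(r)$ and $r\le|\ve|$. Suppose that some $\zeta\in\mc P(\rho/2)$ satisfies $|\zeta-x|\le|T|r/2$. Let $z(c')$ be the point given by Lemma \ref{lem:shadow} for the parameter $c'$ and $w=0$. On $B(c,r)$ we have
$$z(c')-c'=\zeta-x-T(c'-c)+O(\rho^{14/5}).$$
By Rouch\'e's theorem this function vanishes at some $c'\in B(c,3r/4)$. Then $0$ is periodic for $p_{c'}$, so $c'\in M$. This is a contradiction.

Almost every point enters $B$, both for $(f,\omega)$ and for $(p_c,\omega_c)$. If $B(x,|T|r/4)$ met $J$, or if $B(c,\sigma)$ had positive measure $\omega_c$, then Lemma \ref{lem:shadow} (2), (3) would produce such a point $\zeta$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
\emph{Step 1.} Let $\gamma=(2-h)/30$ and
$$t_\pm:=h+A(U(x)-U(a))\pm\rho^h\kappa^{h/2+\gamma}.$$
By (\ref{eq:holder}), $|t_\pm-h|=\Ot(\rho^h\kappa^{h/2})$. We apply Propositions \ref{prop:Lambda} and \ref{prop:I}. The error terms are
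$$\Ot\big(\kappa+\kappa^{h/2+1/4}+\kappa^{h/2+1/20}\big),$$
and they are smaller than $\kappa^{h/2+\gamma}$ by a power of $\kappa$. So for all $w\in B$,
\begin{equation}\label{eq:pm}
\Lambda(c,w,t_-)\ge1+\kappa,\qquad\Lambda(c,w,t_+)\le1-\kappa.
\end{equation}
Moreover $\rho^h\kappa^{h/2+\gamma}\le|\ve|^{h/2+\eta}$, where $\eta=\gamma/22$.

\emph{Step 2.} We check that $J_c$ meets $B$. The annulus $B(x,\rho^2/4)\setminus B(x,3\sigma)$ has positive measure $\omega$ by Lemma \ref{lem:balls}. So there is $\zeta\in\mc P(\rho/2)$ with $2\sigma\le|\zeta-x|\le\rho^2/2$. The corresponding branch $w\mapsto\sqrt{z-c}$ maps $B$ into a compact subset of $B$. Its fixed point is a repelling periodic point of $p_c$.

Let $\omega'$ be a conformal measure of $p_c$ with exponent $t\le d(c)$, given by (F5). Then $\omega'(B)>0$, and $\int_B\Lambda(c,w,t)\,d\omega'\le\omega'(B)$ by (\ref{eq:bowen}). Since $\Lambda$ decreases in $t$, (\ref{eq:pm}) gives $d(c)\ge t>t_-$. This proves (1).

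\emph{Step 3.} In the cases (2) and (3) the measure $\omega_c$ has exponent $d(c)$, and almost every point returns to $B$. (In the case (3), apply Lemma \ref{lem:entry} to $p_c$.) Moreover
$$\omega_c(B(0,\rho^{5/4}))\le\rho^{1/5}\omega_c(B).$$
In the case (2) this is Lemma \ref{lem:dist}. In the case (3) it follows from the definition of $\mc E_k$ and $d(c)\ge1$, as soon as $\rho<1/k$.

So (\ref{eq:bowen}) gives $\int_B\Lambda(c,w,d(c))\,d\omega_c\ge(1-\kappa^2)\omega_c(B)$. By (\ref{eq:pm}), $d(c)<t_+$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:der}}]
\emph{Step 1.} Let $\eta'=\eta/10$ and $r=\dist(c,M)/2$. Write $\Phi(c')=A(U(a+T(c'-a))-U(a))$. Theorem \ref{thm:main} (2) and Lemma \ref{lem:dist} apply to every $c'\in B(c,r)$. With (\ref{eq:dyadic}) and (\ref{eq:holder}) they show that on this disc
\begin{equation}\label{eq:disc}
|d-h-\Phi|\le C|\ve|^{h/2+\eta},\qquad|\Phi|+r^2|\nabla^2\Phi|\le|\ve|^{h/2+o(1)}.
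\end{equation}

We use an observation of T. Ransford \cite{Ra}. Transport the equilibrium state of $p_c$ by the holomorphic motion of the Julia set, and divide its Lyapunov exponent by its entropy. This gives a harmonic function $H$ on $B(c,r)$ with $H\ge1/d$ and $H(c)=1/d(c)$. In particular $H$ and $1/d$ have the same gradient at $c$.

By (\ref{eq:disc}), $H-H(c)\ge-|\ve|^{h/2+o(1)}$ on $B(c,r)$. So Harnack's inequality gives $|\nabla^2H|\le|\ve|^{h/2+o(1)}r^{-2}$ on $B(c,r/2)$. Since $d\ge1/H$ and $s\mapsto1/s$ is convex, for $0<s\le r/2$ we get
$$d(c+sv)\ge d(c)+s\,d'_v(c)-|\ve|^{h/2+o(1)}s^2r^{-2}.$$
Comparing this with (\ref{eq:disc}), we obtain
$$s\big(d'_v(c)-\Phi'_v(c)\big)\le C|\ve|^{h/2+\eta}+|\ve|^{h/2+o(1)}s^2r^{-2}.$$
We take $s=r|\ve|^{\eta/2}$ and use both $v$ and $-v$. This gives $|d'_v(c)-\Phi'_v(c)|\le|\ve|^{h/2-1+\eta'}$, which is the required formula.

\emph{Step 2.} Let $\Psi$ be the Riemann map of the exterior of $M$. By Makarov's theorem \cite{Ma}, for almost every $\theta$ we have $|\Psi'(Re^{i\theta})|=(R-1)^{o(1)}$ when $R\to1^+$. So $\dist(c,M)=|c-a|^{1+o(1)}$ along almost every ray, and its landing point $a$ is SCE. Thus the formula holds on the whole closed disc with center $c$ and radius $r=|\ve|^{1+o(1)}$.

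On this disc $|\nabla\Phi|\le|\ve|^{h/2-1+o(1)}$, by Lemma \ref{lem:dist} and (\ref{eq:dyadic}). On the other hand,
$$\Delta\Phi=\frac{A|T|^2h^2}4\int|y-x|^{-h/2-2}d\omega(y)\ge C^{-1}|\ve|^{-h/2-2}\omega(B(a,|\ve|))=|\ve|^{h/2-2+o(1)}.$$
By Green's formula, $|\nabla\Phi|\ge|\ve|^{h/2-1+o(1)}$ at some point of the boundary of the disc.
\end{proof}

\section{The potential on the real line and proof of Theorem \ref{thm:real}}\label{sec:real}

\subsection{}
For almost every non-hyperbolic real $a$, the following holds in addition to the SCE property (see \cite{Ly}, \cite{AM1}, \cite{AM2}). The map $f$ has an absolutely continuous invariant probability measure $\mu$ on $\R$. The critical trajectory is equidistributed with respect to $\mu$, and
\begin{equation}\label{eq:typical}
\lim_{n\to\infty}\frac1n\log\Gamma_n=\int\log|2y|\,d\mu(y).
\end{equation}
In this section $a$ is such a parameter. In particular $0$ is not preperiodic, and $a\neq-2$.

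The support $\mc A$ of $\mu$ is a cycle of intervals, and one of them contains $0$ in its interior. On each of them the return map is topologically exact, and periodic points are dense (see \cite{MS}).

A conformal map defined near a real point is called \emph{real} if it preserves the real axis. Let $\nu$ be a measure and $s<1$. We say that a real conformal map $g$ is \emph{$s$-smooth for $\nu$} at $x_0\in\R$ if
$$x\mapsto\int\frac{|g'(z)|^h}{|g(x)-g(z)|^s}\,\chi(z)\,d\nu(z),\qquad x\in\R,$$
coincides almost everywhere near $x_0$ with a $C^\infty$ function. Here $\chi$ is a smooth cut-off function, supported in the domain of $g$ and equal to $1$ near $x_0$. The property does not depend on $\chi$. By conformality, if $g$ is $s$-smooth for $\omega$, then so is its composition with a real inverse branch of $f^k$.

Next, let $\nu$ be a Radon measure on $\C$, symmetric with respect to $\R$, such that for some $\varrho>1$
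\begin{equation}\label{eq:homog}
\nu(\varrho E)=\varrho^h\nu(E)\quad\textrm{for all Borel sets }E.
\end{equation}
Then $\nu(B(0,R))\le CR^h$. We call $\nu$ \emph{$s$-flat} if there exists $N$ such that
$$\int\Big(\int_\R\vp(x)|x-z|^{-s}dx\Big)d\nu(z)=0$$
for every $\vp\in C_c^\infty(\R)$ whose moments of order less than $N$ vanish. For large $N$ the outer integral converges absolutely.

Put $s_j:=h/2-2j$ for $j\ge0$. The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:flat}
Let $\nu$ be as above.
\begin{enumerate}
\item If some $g$ is $s_j$-smooth for $\nu$ at $0$, then $\nu$ is $s_j$-flat. If also $g''(0)\neq0$, then $\nu$ is $s_{j+1}$-flat.
\item If $\nu$ is $s_j$-flat, then the identity is $s_j$-smooth for $\nu$ at every real point.
\item If $\nu$ is $s_j$-flat for every $j$, then it is invariant under real translations.
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:rough}
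No real conformal map is $(h/2)$-smooth for $\omega$ at an interior point of $\mc A$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $q\in\mc A$ be periodic, and choose a period $n$ for which $\varrho=Df^n(q)>1$. Let $\psi_q$ be the Poincar\'e function. It is entire and real, with $\psi_q(0)=q$, $\psi_q'(0)=1$ and $\psi_q(\varrho u)=f^n(\psi_q(u))$. Define
$$\nu_q:=|\psi_q'|^{-h}\psi_q^*\omega.$$
This measure satisfies (\ref{eq:homog}), and its support is $\psi_q^{-1}(J)$.

Let $(S_j)$ be the statement that some real conformal map is $s_j$-smooth for $\omega$ at an interior point of $\mc A$. Such a map is $s_j$-smooth on a subinterval of $\mc A$. By exactness this subinterval contains a preimage of $q$, and the preimage is not critical, because $0$ is not preperiodic. So some map is $s_j$-smooth for $\nu_q$ at $0$. By Lemma \ref{lem:flat} (1), the statement $(S_j)$ implies that all the measures $\nu_q$ are $s_j$-flat.

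\emph{Step 2.} Fix a periodic point $q$ in the interior of the component of $\mc A$ that contains $0$, and write $\psi=\psi_q$. By exactness there is a real $u\neq0$ with $\psi(u)=q$. Let $g_0,g_1,g_2$ be the real local inverses of $\psi$ that send $q$ to $0$, $u$ and $\varrho u$.

We claim that one of the maps $g_1\circ g_0^{-1}$, $g_2\circ g_0^{-1}$ is not affine. Otherwise $\psi$ is invariant under both affine maps. Their linear parts are $\pm1$, since $\psi$ is not constant. So $\psi$ is invariant under a non-trivial translation. By Ritt's theorem \cite{Ri}, a polynomial with a periodic Poincar\'e function is conjugate to a power or, up to sign, to a Chebyshev polynomial. This is impossible, since $0$ is not preperiodic.

Hence there is a periodic point $q'\in\mc A$ close to $q$ at which the three functions $g_i''/g_i'$ are not all equal. For some $i$ we then have $(g_i\circ\psi_{q'})''(0)\neq0$.

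Assume $(S_j)$. By Step 1 and Lemma \ref{lem:flat} (2), $g_i$ is $s_j$-smooth for $\omega$ at $q'$. So $g_i\circ\psi_{q'}$ is $s_j$-smooth for $\nu_{q'}$ at $0$. By Lemma \ref{lem:flat} (1), $\nu_{q'}$ is $s_{j+1}$-flat, and Lemma \ref{lem:flat} (2) gives $(S_{j+1})$.

\emph{Step 3.} Suppose that $(S_0)$ holds. Then $\nu_q$ is $s_j$-flat for every $j$. By Lemma \ref{lem:flat} (3), $\psi^{-1}(J)$ is a union of horizontal lines.

There is a real $u$ with $\psi(u)=0$. Then $\varrho u$ is a critical point of $\psi$, and its image $f^n(0)$ is an interior point of the interval $J\cap\R$. So $\psi^{-1}(J)$ contains an arc transversal to $\R$. Hence it has non-empty interior, and so does $J$. This is a contradiction.
\end{proof}

\subsection{}
We can now finish the proof.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:real}}]
\emph{Step 1.} Almost every point of $\mc E_k\cap\R$ is a point of outer density $1$ of this set. The function $d$ is Borel. So by Theorem \ref{thm:main} (3), for almost every non-hyperbolic real $a$,
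\begin{equation}\label{eq:ap}
\aplim_{c\to a}\frac{d(c)-h-A\big(U(a+T(c-a))-U(a)\big)}{|c-a|^{h/2}}=0.
\end{equation}
Together with (\ref{eq:holder}), this proves the statement for $\beta<h/2$.

Suppose that the approximate limit in the theorem vanishes for some $\beta\ge h/2$. Since $T$ is real and non-zero, (\ref{eq:ap}) implies that for $r\to0$
\begin{equation}\label{eq:measure}
r^{-h/2}\big(U(a+r\xi)-U(a)\big)\to0\quad\textrm{in measure, for }\xi\in[-1,1].
\end{equation}
We will show that this contradicts Proposition \ref{prop:rough}.

\emph{Step 2.} Equidistribution and (\ref{eq:typical}) show that the averages of $\log^+(\delta/|a_j|)$ converge to $\int\log^+(\delta/|y|)\,d\mu$. This integral, and $\mu([-\delta,\delta])$, tend to $0$ with $\delta$. So for small $\delta$ the times $n$ such that
\begin{equation}\label{eq:times}
|a_{n-i}|\ge\delta\la^{-i/4}\quad\textrm{for all }0\le i<n
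\end{equation}
have lower density at least $1/2$. We choose a sequence of such times along which $a_n$ converges to an interior point $x_0$ of $\mc A$.

By (F1) and (\ref{eq:times}), there is $r_1>0$ such that the branch $\gamma_n$ of $f^{-(n-1)}$ with $\gamma_n(a_n)=a$ is univalent on $B(a_n,r_1)$. Moreover $|Df^i(a_{n-i})|\ge C^{-1}\la^i$ for $i<n$. Let $r_n=1/\Gamma_{n-1}$. Passing to a subsequence, we may assume that $g_n:=(\gamma_n-a)/r_n$ converges near $x_0$ to a real conformal map $g$.

We claim that
\begin{equation}\label{eq:growth}
\omega(B(a,Rr_n))\le CR^Cr_n^h\quad\textrm{for all }R\ge1.
\end{equation}
Let $k=\lceil C_1\log(2R)\rceil$, with $C_1$ large. If $k\ge n-1$, then $r_n\ge4^{-k}$ and the claim is trivial. Otherwise
$$\sum_{k<i<n}\frac{Rr_n\Gamma_{n-i-1}}{|a_{n-i}|}=\sum_{k<i<n}\frac{R}{|Df^i(a_{n-i})|\,|a_{n-i}|}\le CR\la^{-k/2},$$
which is small. So $f^{n-k-1}$ is univalent on $B(a,Rr_n)$, with bounded distortion. The measure of this disc is therefore at most $C\Gamma_{n-k-1}^{-h}\le C4^{kh}r_n^h$.

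\emph{Step 3.} Let $\nu_n$ be the image of $r_n^{-h}\omega$ under $y\mapsto(y-a)/r_n$. Near $0$ it equals $(g_n)_*(|g_n'|^h\omega)$. Using a cut-off function $\chi$ at $x_0$, we write
$$r_n^{-h/2}\big(U(a+r_n\xi)-U(a)\big)=P_n(\xi)+Q_n(\xi),$$
where
$$P_n(\xi)=\int|\xi-g_n(z)|^{-h/2}|g_n'(z)|^h\chi(z)\,d\omega(z).$$

On a small interval around $0$, the functions $P_n$ converge uniformly to the analogous integral $P$ for $g$, by (\ref{eq:dyadic}). Up to a constant, $Q_n$ is the potential of a part of $\nu_n$ that lies at a definite distance from this interval. By (\ref{eq:growth}), there is $N$ such that each derivative of $Q_n$ of order at least $N$ is bounded there, uniformly in $n$.

By (\ref{eq:measure}), $Q_n\to-P$ in measure. So the Taylor polynomials of $Q_n$ of degree less than $N$ are bounded on half of the interval, and hence their coefficients are bounded. Thus a subsequence of $Q_n$ converges in $C^\infty$, and $P$ is smooth. This means that $g$ is $(h/2)$-smooth for $\omega$ at $x_0$, contrary to Proposition \ref{prop:rough}.
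\end{proof}

\appendix
\section{}\label{app}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:flat}}]
Write $s=s_j$.

\emph{Step 1.} We prove (1). We may assume that $g(z)=z+bz^2+\dots$, with $b$ real. The function
$$K(x,z):=\Big|\frac{g(x)-g(z)}{x-z}\Big|^{-s}|g'(z)|^h\chi(z)$$
is smooth, and near $(0,0)$
$$K(x,z)=1+b\big((2h-s)(\re z-x)+(2h-2s)x\big)+O(|x|^2+|z|^2).$$
By assumption, $P(x)=\int|x-z|^{-s}K(x,z)\,d\nu(z)$ is smooth near $0$.

Let $\vp\in C_c^\infty(\R)$ have $N$ vanishing moments, where $N$ is large, and let $r=\varrho^{-n}$. Then $\int\vp(x)P(rx)\,dx=O(r^N)$. By (\ref{eq:homog}), the same integral equals
$$r^{h-s}\int\Big(\int\vp(x)|x-z|^{-s}K(rx,rz)\,dx\Big)d\nu(z).$$
We replace $K(rx,rz)$ by its Taylor polynomial of first order. Because of the vanishing moments, the inner integral changes by $O(r^2(1+|z|)^{2-s-N})$, and this is integrable with respect to $\nu$. So the expression equals $r^{h-s}(I_0+rI_1+O(r^2))$, where $I_0$ and $I_1$ come from the constant and the linear term. Hence $I_0=I_1=0$.

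The equality $I_0=0$ means that $\nu$ is $s$-flat. Applied to $x\vp(x)$, it shows that the term $(2h-2s)x$ does not contribute to $I_1$. Next,
$$|x-z|^{-s}(\re z-x)=-\frac1{2-s}\frac{\partial}{\partial x}|x-z|^{2-s}.$$
If $b\neq0$, then, since $2h-s>0$, the equality $I_1=0$ becomes
$$\int\Big(\int\vp'(x)|x-z|^{2-s}dx\Big)d\nu(z)=0.$$
Every test function with $N+1$ vanishing moments has the form $\vp'$. So $\nu$ is $(s-2)$-flat.

\emph{Step 2.} We prove (2). Flatness means that for large $N$, near $x_0$ and in the sense of distributions,
$$\frac{d^N}{dx^N}\int|x-z|^{-s}\chi(z)\,d\nu(z)=-\int(1-\chi(z))\frac{\partial^N}{\partial x^N}|x-z|^{-s}d\nu(z).$$
The right-hand side is smooth near $x_0$.

\emph{Step 3.} We prove (3). Let $\vp$ be a Schwartz function whose Fourier transform has compact support not containing $0$. By approximation, the identities that define flatness hold for $\vp$. For $t>0$ put
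$$F(t):=\int\Big(\int\vp(x)e^{-t|x-z|^2}dx\Big)d\nu(z).$$
Using the Fourier transform, we see that there is $c_1>0$ such that, for every $N$, the inner integral is
$$O\big(t^{-1/2}e^{-c_1/t}(1+|\re z|)^{-N}e^{-t(\im z)^2}\big).$$
So $|F(t)|\le Ct^{-1/2}e^{-c_1/(2t)}$. For $0<b<1/2$ we have
$$\int\vp(x)|x-z|^{-2b}dx=\frac1{\Gamma(b)}\int_0^\infty t^{b-1}\int\vp(x)e^{-t|x-z|^2}dx\,dt,$$
where $\Gamma$ is Euler's function. By analytic continuation this holds for all $b<1/2$. We take $b=h/4-j$, which is not an integer, and integrate with respect to $\nu$. We get
$$\int_0^\infty t^{h/4-j-1}F(t)\,dt=0\quad\textrm{for all }j\ge0.$$
Thus all moments of the integrable, exponentially decaying function $u\mapsto u^{-h/4-1}F(1/u)$ vanish. Hence $F\equiv0$.

Let $\nu_t$ be the projection of $e^{-t(\im z)^2}\nu$ to the real axis. We have shown that its Fourier transform is supported at $0$. So $\nu_t$ has a non-negative polynomial density. Since $\nu_t([-R,R])=O(R^h)$ and $h<2$, the density is constant. This holds for every $t>0$. By the uniqueness theorem for the Laplace transform and the symmetry of $\nu$, the measure $\nu$ is invariant under real translations.
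\end{proof}

\end{document}
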